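\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{clm}{Claim}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{exam}{Example}[section]
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\CC{\widehat{\mathbb{C}}}
\def\D{\mathbb{D}}
\def\Rat{\mathrm{Rat}_d}
\def\HH{\mathcal{H}}
\def\V{\mathcal{V}}
\def\N{\mathcal{N}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\title[Boundaries of Hyperbolic Components]{On the Non-Local Connectivity of Boundaries of Hyperbolic Components of Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\HH$ be a hyperbolic component of rational maps of degree $d\geq 2$ with connected Julia sets. We prove that neither $\overline{\HH}$ nor $\partial\HH$ is locally connected if the immediate basin of some attracting cycle contains two critical points. For these components this confirms a conjecture of Milnor. When all critical points lie in periodic Fatou components, it follows that $\partial\HH$ is locally connected exactly when $\HH$ is of disjoint type.
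\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}
Let $\Rat$ be the space of rational maps of degree $d\geq2$. Critical points are always counted with multiplicity. A map is \emph{hyperbolic} if every critical orbit tends to an attracting cycle, and a \emph{hyperbolic component} is a connected component of the set of such maps. The \emph{immediate basin} of an attracting cycle is the union of the Fatou components that meet it.

\begin{defi}[disjoint type]
A hyperbolic component is of \emph{disjoint type} if each attracting cycle of its maps attracts exactly one critical point.
\end{defi}

Wang \cite{W1} showed that, among hyperbolic polynomials with connected Julia set, the disjoint type characterizes combinatorial rigidity. When a cycle attracts two critical points, one of them can be pushed to the Julia set, and the limit map contradicts rigidity. This limit lies on the boundary of the hyperbolic component, and one would like to know what the second critical point does to the boundary as a whole.

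Milnor \cite{Mi3} proved that a component of disjoint type has a semi-algebraic, hence locally connected, boundary. He predicted the opposite in the other cases, first for polynomials and then for algebraic families of rational maps; see also \cite[Conjecture 1.1]{CWY}.

\begin{conj}[Milnor]
If the maps in a hyperbolic component $\HH$ have an attracting cycle with two distinct free critical points in its basin, then $\partial\HH$ is not locally connected.
\end{conj}

Recent results point in the other direction. Cao--Wang--Yin \cite{CWY} studied families of polynomials with periodic critical relations. There $\partial\HH$ is a topological sphere when all free critical points lie in strictly preperiodic Fatou components, so the conjecture needs some restriction. Their examples leave open the case of two critical points in an \emph{immediate} basin. Gao--Wang--Wang \cite{GWW} proved that, for bounded components of polynomials not of disjoint type, the locally connected part of the boundary has full Hausdorff dimension.

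Failure of local connectivity is known for some related sets. These include the cubic connectedness locus (Lavaurs \cite{La}, see also \cite[Appendix B]{EY}), the bundle of filled Julia sets over the Mandelbrot set (Wang \cite{W2}), and deformation spaces of Kleinian surface groups (Bromberg \cite{Br}, Magid \cite{Ma}). We know of no earlier proof for a hyperbolic component of $\Rat$.

\subsection{Main Results}
Closures and boundaries are taken in $\Rat$.

\begin{thm}[main result]\label{main}
Let $d\geq2$ and let $\HH\subset\Rat$ be a hyperbolic component whose maps have connected Julia sets. Suppose that they have an attracting cycle whose immediate basin contains at least two critical points. Then there are a map $g\in\partial\HH$, a neighborhood $\N$ of $g$, and a sequence $g_k\to g$ in $\partial\HH$, such that no $g_k$ lies in the component of $\overline{\HH}\cap\N$ containing $g$.

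In particular, neither $\overline{\HH}$ nor $\partial\HH$ is locally connected.
\end{thm}

Nothing is assumed about the period, the other critical points, or the way in which Fatou components touch. The conclusion also holds in the moduli space. Together with Milnor's result it gives the following dichotomy.

\begin{thm}[periodic case]\label{periodic}
Let $\HH\subset\Rat$ be a hyperbolic component whose maps have connected Julia sets and have all critical points in periodic Fatou components. Then $\partial\HH$ is locally connected if and only if $\HH$ is of disjoint type. The same holds for $\overline{\HH}$.
\end{thm}

\begin{exam}
The component of $z^d$ in $\Rat$ consists of the quasi-Blaschke products and is the counterpart of quasi-Fuchsian space. Its closure is locally connected for $d=2$ and for no larger $d$. Theorem \ref{main} also applies to every bitransitive component of quadratic rational maps, such as that of $1/z^2$. More generally, it applies to the component of every hyperbolic postcritically finite map with a cycle of local degree at least $3$.
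\end{exam}

We do not settle the whole conjecture in $\Rat$. We do not treat disconnected Julia sets, nor the components with captured critical points in which every immediate basin contains only one critical point.

\subsection{Idea of the proof and structure of the paper}
Following a strategy proposed by Milnor \cite{Mi3}, we start from a map in $\partial\HH$ with a critical orbit landing on a parabolic cycle. Near such a map the parameter space is asymptotically periodic in the Lavaurs phase $\sigma$. As in \cite{La,Br}, a single isolated piece of $\overline{\HH}$ in the $\sigma$-plane then produces infinitely many pieces accumulating at one point.

To isolate a piece we need open sets that are certainly disjoint from $\HH$. One is the half-plane $\im\sigma<0$, where the cycle is repelling. For polynomials, escaping orbits provide others. A rational map need not have a second basin, so we use instead the parameters with an \emph{additional attracting cycle}. These fill a small cardioid in the $\sigma$-plane. We show that $\HH$ reaches the cusp of this cardioid, and that the cusp can be moved to the line $\im\sigma=0$ and turned so that it opens downwards. The cardioid and the lower half-plane then surround it.

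Section \ref{sec2} contains the tools. Section \ref{sec3} constructs the parabolic map, and Section \ref{sec4} the cusps. The theorems are proved in Section \ref{sec5}.

\section{Preliminary}\label{sec2}

\subsection{Known results}
We use \cite{Mi1} for the basic theory. In particular, an attracting cycle with non-zero multiplier has in its immediate basin a critical point with infinite orbit, and so does every cycle of attracting petals.

\begin{thm}[Blaschke models {\cite[Section 9]{Mi2}, \cite{Mc2}}]\label{models}
Let $f\in\HH$ have connected Julia set. For each Fatou component $U$ meeting a critical orbit, choose a proper holomorphic map $b_U:\D\to\D$ of degree $\deg f|_U$, with $b_U(0)=0$ if $U$ is periodic. Then $\HH$ contains a map whose action on the corresponding Fatou components is conformally conjugate to the system $(b_U)$.
\end{thm}

\begin{thm}[McMullen \cite{Mc1}]\label{stable}
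Suppose that the periods of attracting cycles are bounded in an irreducible algebraic family of rational maps. Then its members are all conjugate, or are all Latt\`es maps.
\end{thm}

The next fact has the same proof as the landing theorem for fixed external rays, by hyperbolic contraction and the Snail Lemma; see \cite{DH1} and \cite[Section 18]{Mi1}.

\begin{fact}[invariant curves]\label{land}
Let $R$ be a quadratic-like map \cite{DH2} with connected filled Julia set $K$. Let $\Gamma$ be a curve outside $K$ with $R(\Gamma(t+2))=\Gamma(t)$. Then $\Gamma(t)$ converges, as $t\to+\infty$, to a fixed point of $R$ which is repelling or has multiplier $1$.
\end{fact}

\subsection{Changing the multiplier}

\begin{lem}[deformation in the closure]\label{deform}
Let $g_n\in\HH$ converge to $g\in\Rat$. Suppose that $0$ is an attracting point of period $p$ for every $g_n$, with the same multiplier $e^{\lambda_0}$. Then there is a holomorphic motion $h_\lambda$ of $\CC$ over $\{\re\lambda<0\}$, based at $\lambda_0$ and fixing $0,1,\infty$, such that $h_\lambda\circ g\circ h_\lambda^{-1}$ belongs to $\overline{\HH}$ and has multiplier $e^\lambda$ at $0$.
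\end{lem}

\begin{proof}
The map $\kappa\mapsto\kappa|\kappa|^{(\lambda-\lambda_0)/\re\lambda_0}$ conjugates multiplication by $e^{\lambda_0}$ to multiplication by $e^\lambda$. Its Beltrami coefficient is holomorphic in $\lambda$ and has modulus $|\lambda-\lambda_0|/|\lambda+\overline{\lambda}_0|<1$. Transport it to the basin of $g_n$ by a linearizing coordinate, and extend it by zero. The normalized solutions form a holomorphic motion $h_{n,\lambda}$. The conjugates of $g_n$ are hyperbolic and continuous in $\lambda$, so they lie in $\HH$. Normalized holomorphic motions form a normal family, and any limit $h_\lambda$ has the required properties.
\end{proof}

\subsection{Perturbation of a parabolic cycle}\label{subsec23}
Let $\omega\neq1$ be a primitive $q$-th root of unity. Let $f_\omega\in\Rat$ satisfy $f_\omega^p(0)=0$ and $(f_\omega^p)'(0)=\omega$, with exactly $q$ attracting petals at $0$. For $f$ close to $f_\omega$ with $f^p(0)=0$, put
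$$
\rho=(f^p)'(0),\qquad G=f^{pq},\qquad \tau=-q^2\log(\rho/\omega),\qquad T=-2\pi i/\tau .
$$
For $\tau\neq0$ we have
\begin{equation}\label{sign}
|\rho|\leq1\iff\re\tau\geq0\iff\im T\leq0 .
\end{equation}
Fix a small disk about $0$ on which every $G$ has a univalent inverse branch $G^{-1}$ fixing $0$. We say that $G^{-k}(z)$ is \emph{defined} if the successive backward iterates of $z$ stay in this disk.

Remove non-resonant terms by a change of coordinate $\xi=z+O(z^2)$ depending holomorphically on $f$. This gives $G(\xi)=\rho^q\xi\,(1+b_1\xi^q+b_2\xi^{2q}+O(\xi^{3q}))$ with $b_1\neq0$. A suitable multiple $w$ of $\xi^{-q}$ then satisfies
\begin{equation}\label{normal}
w\circ G=e^\tau w+\frac{e^\tau-1}{\tau}+\frac{A}{w}+O(|w|^{-2}),
\end{equation}
where $A$ is holomorphic in $f$ and the error is uniform.

Let $S=\{|\arg(w-L)|<3\pi/4\}$ with $L$ large. The $q$ components of $\{w\in S\}$ are the \emph{attracting petals}, and those of $\{-w\in S\}$ are the \emph{repelling petals}. If $\tau$ is real and non-negative, \eqref{normal} shows that the attracting petals are invariant and that orbits in them tend to $0$. Hence a compact subset of the parabolic basin of $f_\omega$ is attracted to the cycle of $0$ for all nearby $f$ with $\tau\geq0$.

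Given an attracting petal $P^+$, let $P^-$ be the repelling petal that shares with it the ray $\arg w=-\pi/2$. For $\tau=0$ there are univalent Fatou coordinates on $P^\pm$, continuous in $f$, with $\varphi^\pm\circ G=\varphi^\pm+1$. We normalize them by
$$
\varphi^+=w-A\log w+O(1/w),\qquad \varphi^-=w-A\log(-w)-\pi iA+O(1/w).
$$
The image $\varphi^+(P^+)$ contains a right half-plane independent of $f$.

The following is a form of the parabolic implosion theorem of Douady and Lavaurs \cite{La,Sh}. We include a proof, since we need it backwards in time and for a range of transit times.

\begin{prop}[passing the gate]\label{gate}
Let $f_n\to f$ with $\tau(f)=0$ and $\tau(f_n)\neq0$. Assume that $\im T_n$ is bounded, that $k_n\to+\infty$, and that $z_n\to z\in P^-$. In both cases below, $G_n^{-k_n}(z_n)$ is defined for large $n$.
\begin{enumerate}
\item If $\re T_n-k_n\to+\infty$, then $G_n^{-k_n}(z_n)\to0$.
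\item If $k_n-T_n\to\sigma$ and $z'\in P^+$ satisfies $\varphi^+(z')=\varphi^-(z)-\sigma$, then $G_n^{-k_n}(z_n)\to z'$.
\end{enumerate}
\end{prop}

\begin{proof}
We omit the index $n$ from $\tau$, $T$, $A$ and $k$. Let $\Delta$ be the rhombus where $|\arg v|<\pi/4$ and $|\arg(T-v)|<\pi/4$. Put $\ell(v)=\min(|v|,|T-v|)$ and
$$
E(v)=\frac{e^{\tau v}-1}{\tau}=\frac T\pi\,e^{-\pi iv/T}\sin\frac{\pi v}T .
$$
On $\Delta$ we have $|E|\asymp\ell$, $|E'|\asymp1$ and $\tau=O(1/\ell)$. The argument of $E$ decreases by about $\pi$ from one end of $\Delta$ to the other. So on the part of $\Delta$ where $\ell$ is large there is a holomorphic map $\iota$ to the $z$-plane with $w\circ\iota=E$, sending the left end into $P^+$ and the right end into $P^-$.

The function $E$ conjugates $v\mapsto v+1$ to the affine part of \eqref{normal}. Therefore, away from the boundary of the domain of $\iota$,
$$
G_n^{-1}(\iota(v))=\iota(v'),\qquad v'=v-1-\frac{Ae^{-\tau v}}{E(v)}+O(\ell(v)^{-2}).
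$$
Define
$$
W(v)=v-A\Big(\log\frac{1-e^{-\tau v}}{\tau}+e^{-\tau v}-1\Big),
$$
with the principal logarithm at the left end. Then $W'=1-Ae^{-\tau v}/E$ and $W''=O(\ell^{-2})$, so
\begin{equation}\label{abel}
W(v')=W(v)-1+O(\ell(v)^{-2}),\qquad W(v)=v+O(\log\ell(v)).
\end{equation}
The argument of $(1-e^{-\tau v})/\tau$ increases by about $\pi$ across $\Delta$. Hence, as $n\to\infty$ with $v$ fixed, $E(v)=E(T+v)\to v$, and at the two ends
\begin{equation}\label{ends}
W(v)\to v-A\log v,\qquad W(T+v)-T\to v-A\log(-v)-\pi iA .
\end{equation}

Fix a large integer $j$. By \eqref{ends}, for large $n$ we have $G_n^{-j}(z_n)=\iota(v_0)$ with $W(v_0)=T+\varphi^-(z)-j+O(1/j)$. Follow the backward orbit $v_0,v_1,\dots$ for $k-j$ steps in case (1), and for $k-2j$ steps in case (2). Each step lowers $\re v_i$ by at least $1/2$. So, as long as the orbit stays in $\Delta$ with $\ell(v_i)\geq j/2$, the errors in \eqref{abel} add up to $O(1/j)$, and
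\begin{equation}\label{orbit}
W(v_i)=T+\varphi^-(z)-j-i+O(1/j).
\end{equation}
In the stated range of $i$, the right-hand side has bounded imaginary part, and its real part lies between $j-O(1)$ and $\re T-j+O(1)$. By the second estimate in \eqref{abel}, $v_i$ is then far from $\partial\Delta$ and $\ell(v_i)\geq 3j/4$. By induction, \eqref{orbit} holds throughout the range.

In case (1) we get $\ell(v_{k-j})\to\infty$, which proves the assertion. In case (2), \eqref{ends} and \eqref{orbit} show that each limit point $y$ of $G_n^{-(k-j)}(z_n)$ lies in $P^+$ and satisfies $\varphi^+(y)=\varphi^+(z')+j+O(1/j)$. The last $j$ backward steps take $y$, inside $P^+$, to within $O(1/j)$ of $z'$. Let $j\to\infty$.
\end{proof}

\section{A Parabolic Map on the Boundary}\label{sec3}

From now on $\HH$ is as in Theorem \ref{main}.

\subsection{Choice of the critical orbits}

\begin{lem}[starting map]\label{start}
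There is $f_*\in\HH$ with an attracting cycle $(a_i)_{i\in\mathbb{Z}/p}$ of non-zero multiplier, contained in Fatou components $U_i\ni a_i$, whose critical points $c_1,\dots,c_{2d-2}$ have the following properties.
\begin{enumerate}
\item Each $c_j$ with $j\geq3$ satisfies a relation $f_*^{m_j}(c_j)=c_{i_j}$. If $c_j$ is attracted to $(a_i)$, then $i_j=1$ and $m_j\geq0$. Otherwise $m_j\geq1$, and $c_{i_j}$ is a periodic critical point chosen once for each of the other cycles.
\item $c_1\in U_0$, and the number of distinct preimages of $a_1$ in $U_0$ equals the local degree of $f_*$ at $c_1$.
\item For some $0\leq l<p$, we have $c_2\in U_{-l}$, and $a'=f_*^l(c_2)$ is a preimage of $a_1$ different from $a_0$. No other point of $U_{-l}$ is sent to $a'$ by $f_*^l$.
\end{enumerate}
\end{lem}

\begin{proof}
We apply Theorem \ref{models}. Let $U_i$ be the components of an immediate basin with at least two critical points, and let $D_i$ be the degree on $U_i$. We write $b_i$ for $b_{U_i}$. On components of degree one we use the identity.

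\textbf{Case 1:} \emph{some $D_i\geq3$}, say $D_0\geq3$. The polynomial $z^{D_0-1}(z-1)$ has a critical point $c_1=0$ of local degree $D_0-1$, and a simple critical point $c_2$. The value at $c_2$ has $D_0-2\geq1$ further preimages, all non-critical. Restrict the polynomial to the preimage of a large disk. Identify source and target with $\D$ so that one of these preimages and the value at $c_2$ both become $0$. This defines $b_0$, and we take $l=0$.

\textbf{Case 2:} \emph{all $D_i\leq2$}. Number the components so that $D_0=2$, and let $1\leq l<p$ be minimal with $D_{-l}=2$. Put $b_0(z)=z(z-a')/(1-a'z)$ with $a'=1/2$, and let $c_1$ be its critical point. Let $b_{-l}$ be a quadratic Blaschke product fixing $0$ with critical value $a'$, and let $c_2$ be its critical point.

In both cases, treat the remaining components in the basin of this cycle one by one, each after its image. On each we use a Blaschke product with a single critical point, whose critical value is $c_1$ or an iterated preimage of $c_1$. On the periodic ones we also require that $0$ is fixed. This is possible because the critical value is not $0$, and then $0$ is not critical. On the components attracted to other cycles we use powers of $z$.
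\end{proof}

\subsection{The parabolic limit}
Conjugate $f_*$ so that $a_0=0$, $c_1=\infty$ and $c_2=1$. Rational maps with an ordered list of their critical points form an algebraic set of pure dimension $2d+1$.

\begin{defi}[the variety $\V$]
Let $\V$ be the subset defined by the $2d-1$ equations
$$
c_1=\infty,\qquad c_2=1,\qquad f^p(0)=0,\qquad f^{m_j}(c_j)=c_{i_j}\quad(3\leq j\leq 2d-2).
$$
On $\V$ we consider the functions $\rho=(f^p)'(0)$ and $s=f^{l+p}(c_2)$.
\end{defi}

Every irreducible component of $\V$ has dimension at least $2$, and $f_*\in\V\cap\{s=0\}$. We usually omit the marking from the notation.

\begin{lem}[finite fibers]\label{finite}
Suppose that $0<|\rho_0|<1$ or that $\rho_0$ is a root of unity. Then $\V\cap\{\rho=\rho_0,\ s=0\}$ is finite. For each map in this set, $c_1$ has an infinite orbit attracted to the cycle of $0$.
\end{lem}

\begin{proof}
The cycle of $0$ attracts a critical point with infinite orbit. By the equations, every such critical point lands on $c_1$. So every attracting cycle is the cycle of $0$ or contains one of the periodic points $c_{i_j}$, and the periods are bounded. None of these maps is a Latt\`es map. By Theorem \ref{stable}, each irreducible component of the set consists of conjugate maps. A conjugacy class has only finitely many normalized marked representatives.
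\end{proof}

\begin{lem}[parabolic limit]\label{limit}
There is a primitive $q$-th root of unity $\omega$, with $q\geq3$, and a map $f_\omega\in\V$ with $(\rho,s)=(\omega,0)$, such that the following hold.
\begin{enumerate}
\item $f_\omega$ is the limit, as $\varepsilon\downarrow0$, of maps $f_\varepsilon\in\V\cap\HH$ which are conjugate to $f_*$ by marking-preserving quasiconformal maps and have $\rho=e^{-\varepsilon}\omega$.
\item The point $0$ has exact period $p$ and exactly $q$ attracting petals. The only critical point in the Julia set is $c_2$, and it is simple.
\item For all maps in $\overline{\HH}$ close to $f_\omega$, the continuation of the cycle of $0$ is non-repelling.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma \ref{deform} to the constant sequence $f_*$. This gives a holomorphic curve in $\V\cap\HH\cap\{s=0\}$, on which $\rho=e^\lambda$. It lies in an irreducible component $Z$ of $\V\cap\{s=0\}$. By Lemma \ref{finite}, $Z$ is an algebraic curve. So $\rho:Z\to\C$ is a finite covering over the complement of a finite set. Choose $\omega$ of order $q\geq3$ outside this set. The parameters $\lambda=\log\omega-\varepsilon$ give a lift of a segment ending at $\omega$, which converges in $Z$. This proves (1).

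Since $\omega\neq1$, the point $0$ is a simple fixed point of $f_\omega^p$. The $p$ points of the cycle of $f_\varepsilon$ therefore have distinct limits. All infinite critical orbits pass through $c_1$, so there is only one cycle of petals. The points $c_j$ with $j\neq2$ are attracted to the parabolic cycle or to superattracting cycles, while $c_2$ lands on the parabolic cycle. This proves (2).

The postcritical set of $f_\omega$ accumulates only on the parabolic cycle, so there is no other indifferent cycle. For $f$ near $f_\omega$, the number of attracting fixed points of $f^p$ thus takes one value when the continued cycle is attracting, and a smaller value when it is not. This number is constant on $\HH$, and $f_\varepsilon\in\HH$. This proves (3).
\end{proof}

From now on we use the notation of Subsection \ref{subsec23} for this map $f_\omega$.

\subsection{A path to the free critical point}
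The next lemma is where we use that $c_2$ lies in the immediate basin.

\begin{lem}[path in the repelling petal]\label{path}
For $f_\omega$ there are petals $P^\pm$, a point $z_0\in P^-$, a path $\gamma$ from $0$ to $z_0$, and integers $\nu<m$ with the following properties.
\begin{enumerate}
\item $\gamma\setminus\{0\}\subset P^-$, and $\gamma$ is tangent at $0$ to the ray $\arg w=-\pi/2$ in $P^+\cap P^-$. Apart from its endpoints, $\gamma$ lies in the parabolic basin.
\item $f_\omega^\nu$ is locally injective at $z_0$ and sends it to $c_2$. Moreover
$$
f_\omega^m(z)=C(z-z_0)^2+O((z-z_0)^3),\qquad C\neq0 .
$$
Near $z_0$ the path is a smooth arc, whose image under $f_\omega^m$ is tangent at $0$ to an attracting direction.
\item If $e^{i\theta}$ is the attracting direction of $P^+$, then
\begin{equation}\label{orient}
\im\frac{C}{e^{i\theta}\,(\varphi^-)'(z_0)^2}<0 .
\end{equation}
\end{enumerate}
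\end{lem}

\begin{proof}
Some critical point lies in the immediate parabolic basin, hence so do $c_1$ and $f_\omega(c_1)$. Join $f_\omega(c_1)$ to a point $a_i$ of the parabolic cycle by a simple arc $\alpha$ in this basin, ending with a straight segment in an attracting direction. Perturb it to simple arcs $\alpha_\varepsilon$ from $f_\varepsilon(c_1)$ to the point $a_i$ of $f_\varepsilon$, translating the final segment. Since $\tau(f_\varepsilon)>0$, the arc $\alpha_\varepsilon$ lies in the attracting basin for small $\varepsilon$. Thus $i=1$ and $\alpha_\varepsilon\subset U_1$.

Consider the lifts of $\alpha_\varepsilon$ by $f_\varepsilon$ that start at $c_1$. They end at distinct points. Otherwise two of them would bound a disk in $U_0$, and its image would be a relatively compact open subset of $U_1$ with boundary in a simple arc, which is impossible. By Lemma \ref{start}(2), one lift ends at $0$ and another ends at $a'$. Together they form a path from $0$ to $a'$. Its lift by $f_\varepsilon^l$ starting at $a_{-l}$ ends at $c_2$, by Lemma \ref{start}(3).

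These paths are equicontinuous, because $f_\varepsilon\to f_\omega$ and $\alpha_\varepsilon\to\alpha$. A limit is a path from $a_{-l}$ to $c_2$, whose image under $f_\omega^{l+1}$ runs along $\alpha$ backwards and then forwards. Lift it along the cycle so that it starts at $0$. We obtain a path $\beta$ from $0$ to a point $y$, which is $c_2$ or an iterated preimage of $c_2$. It starts in an attracting petal $P^+$, and its interior lies in the Fatou component containing $P^+$.

The point $c_2$ is not periodic and is the only critical point in the Julia set. So $y$ is outside the closure of the postcritical set. Keeping the end of $\beta$, we modify it in its Fatou component so that it starts along the ray $\arg w=-\pi/2$ of $P^+\cap P^-$ and meets the closure of the postcritical set only at $0$.

The branches $G^{-n}$ tend to $0$ uniformly on $P^-$, and they continue analytically along the rest of $\beta$. They omit the postcritical set, so they form a normal family there. Hence they tend to $0$ uniformly along $\beta$. By the flower theorem and compactness, for large $n$ the path $\gamma=G^{-n}(\beta)$ lies in $P^-\cup\{0\}$. Its endpoint $z_0$ reaches $c_2$ after some number $\nu$ of iterates, without meeting a critical point before. This gives (1), and it gives (2) for every $m\geq\nu+l+p$ with $m\equiv\nu+l\pmod p$.

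Replacing $m$ by $m+p$ multiplies $C$ by $\omega$. As $q\geq3$, some choice of $m$ satisfies \eqref{orient}.
\end{proof}

We now redefine $s$ as $f^{m-\nu}(c_2)$. Near $f_\omega$ this does not change the zero set of $s$ in $\V$.

\section{Perturbation of the Free Critical Orbit}\label{sec4}

\subsection{The return map}
Let $D$ be the disk of small radius $r$ about $z_0$, and let $D/2$ be the concentric disk of radius $r/2$. The path $\gamma$ meets $\partial D$ at a single point $e$. We cut it there and parameterize it by $[0,1]$. Thus $\gamma(0)=0$, $\gamma(1)=e$, and $\gamma([0,1))\cap\overline D=\emptyset$. Write $Q=f^m|_{\overline D}$.

Let $N$ be the intersection of $\V$ with a closed ball about $f_\omega$, and let $\partial N$ be its intersection with the boundary sphere. By Lemmas \ref{finite} and \ref{path}, we can take $r$ and then $N$ so small that the following hold for $f\in N$.
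\begin{itemize}
\item[(N1)] $(\rho,s)=(\omega,0)$ only if $f=f_\omega$.
\item[(N2)] $\overline D\cup\gamma((0,1])\subset P^-$, and $|Q''-2C|<|C|$ on $\overline D$. The map $Q$ has one critical point in $D$, with critical value $s$. It has two zeros in $\overline D$, both in $D/2$. On $\partial D$ we have $\re\big((z-z_0)Q'/Q\big)>0$.
\item[(N3)] The segment $I=(0,Q(e)]$ lies in the part $|\arg w|<\pi/4$ of an attracting petal. If $\tau\geq0$, then $c_1$ and all points of $\gamma$ are attracted to the cycle of $0$.
\end{itemize}
Fix $\delta>0$ with $6\delta<|C|r^2$, such that
\begin{equation}\label{delta}
|\rho-\omega|+|s|>3\delta\ \text{ on }\partial N,\qquad |Q|>\delta\ \text{ on }\overline D\setminus(D/2)\ \text{ for all } f\in N.
\end{equation}
For a given $k$ we write $\Psi=G^{-k}$.

\begin{lem}[backward orbits]\label{back}
There is $M_0$ such that for each $k\geq M_0$ there is $\varepsilon_k>0$ with the following properties for $f\in N$.
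\begin{enumerate}
\item If $|\tau|\leq\varepsilon_k$, then $\Psi$ is defined on $\overline D\cup\gamma$, it satisfies $|\Psi|<\delta$ there, and $\Psi(\overline D)\cap I=\emptyset$.
\item If $|\im T|\leq1$ and $\re T\geq k+M_0$, then $\Psi$ is defined on $\overline D$ and satisfies $|\Psi|<\delta$ there.
\end{enumerate}
In both cases $|\rho-\omega|<\delta$.
\end{lem}

\begin{proof}
For $\tau=0$, the maps $G^{-k}$ tend to $0$ uniformly on $P^-$, and on $\overline D$ they do so along the repelling direction. So (1) holds for $\tau=0$ and large $k$. For fixed $k$ it extends to small $|\tau|$ by compactness. Part (2) follows from Proposition \ref{gate}(1) by contradiction, since $N$ and $\overline D$ are compact.
\end{proof}

In either situation the return map $R=\Psi^{-1}\circ Q$ is a restriction of $f^{m+kpq}$. It is a proper map of degree two from $Q^{-1}(\Psi(D))\subset D/2$ onto $D$.

\begin{defi}[cusp]
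A map $f\in N$ satisfying the hypothesis of (1) or (2) is a \emph{$k$-cusp} if there is $\zeta\in\overline D$ with
$$
Q(\zeta)=\Psi(\zeta),\qquad Q'(\zeta)=\Psi'(\zeta).
$$
That is, $\zeta$ is a fixed point of $R$ with multiplier $1$.
\end{defi}

For a $k$-cusp, \eqref{delta} gives $\zeta\in D/2$, so $|Q'(\zeta)|=|\Psi'(\zeta)|\leq2\delta/r$. The bound on $Q''$ in (N2) gives
\begin{equation}\label{near}
|s-Q(\zeta)|\leq\frac{3}{2|C|}\,|Q'(\zeta)|^2 .
\end{equation}
Hence $|s|<2\delta$, and \emph{no $k$-cusp lies on $\partial N$}.

\subsection{Reaching a cusp}
We push the critical value along a curve which lies in the attracting basin and is invariant under the return map. The last step of the proof is the Douady--Hubbard argument \cite{DH1} for the landing of a parameter ray at a root.

\begin{prop}[a cusp on the boundary]\label{cusp}
Let $k\geq M_0$, and let $\tau_0\in(0,\varepsilon_k]$ be small. Then there is a $k$-cusp which is a limit of maps in $\V\cap\HH\cap\{\tau=\tau_0\}$.
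\end{prop}

\begin{proof}
By Lemma \ref{limit}(1), the set $(N\setminus\partial N)\cap\{\tau=\tau_0\}$ contains a map $f_\varepsilon\in\HH$ with $s=0$. Take an irreducible component of this analytic set through $f_\varepsilon$. It has dimension at least one, and so exactly one by Lemma \ref{finite}. Let $X$ be its normalization, a non-compact Riemann surface. By \eqref{delta}, the part of $X$ where $|s|\leq\delta$ is compact.

For $x\in X$ we define a curve $\Gamma=\Gamma_x$ recursively by
$$
\Gamma(t)=\begin{cases}-t\,Q(e),&-1\leq t\leq0,\\ \Psi(\gamma(t)),&0\leq t\leq1,\\ \Psi(\widetilde\Gamma(t-2)),&t\geq1,\end{cases}
$$
where $\widetilde\Gamma$ is the lift of $\Gamma$ by $Q$ with $\widetilde\Gamma(-1)=e$. The lift stays in $\overline D$. For $t\leq0$ this follows from the last condition in (N2), and for $t\geq0$ from $|\Gamma(t)|<\delta$. We regard $\Gamma_x(t)$ as defined when $s\notin\Gamma_x([-1,t-2])$. This is an open condition on $(t,x)$. Where it holds, $\Gamma_x(t)$ is continuous in $(t,x)$ and holomorphic in $x$.

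Let $\Theta=Q\circ\Psi^{-1}$ on $\Psi(\overline D)$. By Lemma \ref{back}(1) and the injectivity of $\Psi$,
\begin{equation}\label{depth}
\begin{aligned}
&\Gamma(t)\notin\Psi(\overline D)&&\text{for }t<1,\\
&\Gamma(t)\in\Psi(\overline D)\ \text{ and }\ \Theta(\Gamma(t))=\Gamma(t-2)&&\text{for }t\geq1 .
\end{aligned}
\end{equation}
So every point of $\Gamma$ has an iterate in $\overline I\cup\gamma$. By (N3), $\Gamma$ lies in the attracting basin of the cycle of $0$. Put
$$
\mathcal Z=\{(t,x):\ t\geq0,\ \Gamma_x(t)\text{ is defined and equals }s(x)\}.
$$
Every map occurring in $\mathcal Z$ is hyperbolic, since $c_1$ and $c_2$ are attracted and the other critical points obey the equations of $\V$.

\begin{clm}\label{compact}
The projection $\mathcal Z\to[0,+\infty)$ is proper.
\end{clm}

\begin{proof}[Proof of Claim \ref{compact}]
Let $(t_n,x_n)\in\mathcal Z$ with $t_n\to t$. As $|s(x_n)|<\delta$, we may assume that $x_n\to x\in X$. It suffices to show that $\Gamma_x(t)$ is defined. If it is not, there is a least $t'\leq t-2$ with $\Gamma_x(t')=s(x)$. Write $t'=t''+2i$ with $t''\in[-1,1)$. By \eqref{depth}, $\Theta^i(s(x))\notin\Psi(\overline D)$. On the other hand,
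$$
\Theta^i(s(x_n))=\Gamma_{x_n}(t_n-2i),\qquad t_n-2i\to t-2i\geq1 .
$$
So the limit $\Theta^i(s(x))$ lies in $\Psi(\overline D)$. This is a contradiction.
\end{proof}

By the claim, for fixed $t$ the zero set of $s(x)-\Gamma_x(t)$ is a compact analytic subset of $X$, and hence is finite. By Hurwitz's theorem its points persist when $t$ varies. The part of $\mathcal Z$ lying over $\HH$ is open and closed in $\mathcal Z$, since $\HH$ is a component of the hyperbolic maps. Its projection to $[0,+\infty)$ is therefore open and closed. It contains $0$, because of $f_\varepsilon$. So for every $n$ there is $x_n\in X$ over $\HH$ with $s(x_n)=\Gamma_{x_n}(n)$.

Let $x$ be a limit point of $(x_n)$. By \eqref{depth}, $\Theta^i(s(x))\in\Psi(\overline D)$ for all $i$. So the critical value $u=\Psi^{-1}(s)$ of $R$ never leaves $D/2$, and $R$ is quadratic-like with connected filled Julia set. It also follows from \eqref{depth} that $s(x)$ does not lie on $\Gamma_x$, so this curve is defined for all $t$. Its lift $\widetilde\Gamma_x$ avoids the filled Julia set and satisfies $R(\widetilde\Gamma_x(t+2))=\widetilde\Gamma_x(t)$. By Fact \ref{land}, it lands at a fixed point $\zeta$ which is repelling or has multiplier $1$.

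Suppose that $\zeta$ is repelling. Take an arbitrarily small disk $O$ about $\zeta$ which the local inverse of $R$ maps compactly into itself. For some $t_0$, the arc $\widetilde\Gamma_x([t_0,t_0+4])$ lies in $O$. These properties persist for parameters near $x$. For such parameters the curve after time $t_0$ is obtained by iterating the local inverse, so it stays in $O$. Thus $u(x_n)=\widetilde\Gamma_{x_n}(n-2)\in O$ for large $n$ along the subsequence. It follows that $u(x)=\zeta$. But the only preimage of the critical value is the critical point, so $\zeta$ is critical. This contradicts that it is repelling. Hence $\zeta$ has multiplier $1$, and $x$ gives a $k$-cusp.
\end{proof}

\subsection{Moving the cusp}

\begin{prop}[almost indifferent cusps]\label{move}
For all $k,M\geq M_0$ there is a $k$-cusp $g_k\in\partial\HH$ with
$$
T(g_k)=k+M-i/k .
$$
\end{prop}

\begin{proof}
Start with the cusp of Proposition \ref{cusp}. Move $\tau$ from $\tau_0$, inside the half-disk $\{|\tau|\leq\varepsilon_k,\ \re\tau>0\}$, to a value with $\im T=-1/k$ and $\re T>k+M$. Then move $T$ horizontally to $k+M-i/k$. Along this path $\re\tau>0$, and Lemma \ref{back} applies to every $f\in N$ with the given value of $\tau$.

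Lemma \ref{deform} gives a continuous family $g^t\in\V\cap\overline{\HH}$ over the path, consisting of quasiconformal conjugates of the initial cusp. The conjugacies carry $\zeta$ to fixed points $\zeta^t$ of $(g^t)^{m+kpq}$ with multiplier $1$.

Consider the set of $t$ for which $g^t\in N$, $\zeta^t\in\overline D$ and $Q(\zeta^t)=\Psi(\zeta^t)$. It is closed and contains the initial time. For such $t$ the map $g^t$ is a $k$-cusp, so $g^t\notin\partial N$ and $\zeta^t\in D/2$. At nearby times we have
$$
G^k(Q(\zeta^t))=\zeta^t=G^k(\Psi(\zeta^t)),
$$
and $G^k$ is locally injective at $\Psi(\zeta^t)$. So the equality $Q(\zeta^t)=\Psi(\zeta^t)$ persists, and the set is also open. The final map is therefore a $k$-cusp in $\overline{\HH}$. It has a parabolic cycle, so it lies in $\partial\HH$.
\end{proof}

\section{Non-Local Connectivity at the Limit Maps}\label{sec5}

\subsection{The limit map}
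Take $M\geq M_0$ so large that $\varphi^-(\overline D)+M\subset\varphi^+(P^+)$ for every $f\in N$ with $\tau=0$. Let $g_k$ be given by Proposition \ref{move}, with parabolic points $\zeta_k$. Along a subsequence, $g_k\to g\in N\cap\partial\HH$ and $\zeta_k\to\zeta\in D$. We have $\tau(g)=0$. In what follows, $Q$ and $\varphi^\pm$ refer to $g$.

By Proposition \ref{gate}(2), the maps $\Psi$ of $g_k$ converge on $\overline D$ to $(\varphi^+)^{-1}\circ(\varphi^-+M)$. Hence $y=Q(\zeta)$ lies in $P^+$. The function
$$
\Phi=\varphi^--\varphi^+\circ Q
$$
is defined near $\zeta$, and the two cusp equations become
$$
\Phi(\zeta)=-M,\qquad\Phi'(\zeta)=0 .
$$

\begin{lem}[direction of the cusp]\label{direction}
As $M\to\infty$, the maps $g$ tend to $f_\omega$. For large $M$, the number $B=2\Phi''(\zeta)/(\varphi^-)'(\zeta)^2$ satisfies $\im B<0$.
\end{lem}

\begin{proof}
We have $\varphi^+(y)=M+O(1)$. So $y\to0$ and $(\varphi^+)'(y)\sim-qM/y$. The inverse of $\varphi^+$ is univalent on a disk of radius comparable to $M$ about $\varphi^+(y)$. Koebe's theorem thus gives $(\varphi^+)''(y)/(\varphi^+)'(y)^2\to0$. Also
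$$
Q'(\zeta)=(\varphi^-)'(\zeta)/(\varphi^+)'(y)\to0 .
$$
By \eqref{near}, $s(g)\to0$. Then (N1) gives $g\to f_\omega$, and hence $\zeta\to z_0$ and $y/|y|\to e^{i\theta}$. Finally,
$$
\Phi''(\zeta)=(\varphi^-)''(\zeta)-(\varphi^+)''(y)Q'(\zeta)^2-(\varphi^+)'(y)Q''(\zeta)\sim\frac{2qMC}{y}.
$$
The conclusion follows from \eqref{orient}.
\end{proof}

Fix $M$ so large that $\im B<0$, and that $g$ lies in the neighborhood of $f_\omega$ given by Lemma \ref{limit}(3). For $z$ near $\zeta$ put
$$
\mu(z)=\frac{(\varphi^+\circ Q)'(z)}{(\varphi^-)'(z)}=1-\frac{\Phi'(z)}{(\varphi^-)'(z)} .
$$
If $\Phi(z)=\sigma$, then $z$ is a fixed point of the limiting return map $(\varphi^-)^{-1}(\varphi^+\circ Q+\sigma)$, with multiplier $\mu(z)$.

\begin{lem}[a half-circle inside the cardioid]\label{wall}
There is $\eta>0$ with the following property. For every $\sigma$ with $|\sigma+M|=\eta$ and $\im\sigma\geq0$, there is a point $z\in D$ with $Q(z)\in P^+$, $\Phi(z)=\sigma$ and $|\mu(z)|<1$.
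\end{lem}

\begin{proof}
For $\sigma$ close to $-M$, the equation $\Phi(z)=\sigma$ has two solutions close to $\zeta$. By Taylor's formula they satisfy
$$
\mu(z)-1=\pm\sqrt{B(\sigma+M)}\,(1+o(1)),
$$
with one sign for each. Since $\im B<0$, for $\im\sigma\geq0$ the number $B(\sigma+M)$ makes a definite angle with the negative real axis. Its square roots then make a definite angle with the imaginary axis. If $\eta$ is small, the root with negative real part gives $|\mu(z)|<1$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
For any $f\in\Rat$ close to $g$, conjugate $f$ by the translation that moves the continuation of the periodic point $0$ back to $0$. This defines $\tau(f)$ and $T(f)$ on a full neighborhood of $g$. For a small neighborhood $\N$ of $g$, put
$$
Y_k=\{f\in\overline{\HH}\cap\N:\ \tau(f)\neq0,\ |k-T(f)+M|<\eta\}.
$$
This set is open in $\overline{\HH}\cap\N$ and does not contain $g$. It contains $g_k$ for large $k$ in our subsequence. It remains to show that $Y_k$ is also closed in $\overline{\HH}\cap\N$, when $\N$ is small and $k$ is large.

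Suppose not. Since $T$ is bounded on each $Y_k$, there are maps $f_n\in\overline{\HH}$ tending to $g$, and integers $k_n\to\infty$, with $|k_n-T(f_n)+M|=\eta$. We may assume that $k_n-T(f_n)\to\sigma$. By Lemma \ref{limit}(3) and \eqref{sign}, $\im\sigma\geq0$. Let $z$ be the point given by Lemma \ref{wall}.

By Proposition \ref{gate}(2), the maps $G_n^{-k_n}$ converge near $z$ to
$$
\Psi_\sigma=(\varphi^+)^{-1}\circ(\varphi^--\sigma).
$$
We have $Q(z)=\Psi_\sigma(z)$ and $Q'(z)/\Psi_\sigma'(z)=\mu(z)\neq1$. By Hurwitz's theorem there are points $z_n\to z$ with $f_n^m(z_n)=G_n^{-k_n}(z_n)$. Each $z_n$ is a fixed point of $f_n^{m+k_npq}$, and the multipliers tend to $\mu(z)$. So $z_n$ is an attracting periodic point for large $n$. Its period tends to infinity, because $z$ lies in the parabolic basin of $g$ and is not periodic.

Attracting cycles persist under perturbation, and $f_n\in\overline{\HH}$. So $\HH$ contains maps with attracting cycles of arbitrarily large period. This is impossible, since the periods of the attracting cycles are constant on $\HH$.

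Thus $Y_k$ is an open and closed subset of $\overline{\HH}\cap\N$ that separates $g_k$ from $g$. All these maps lie in $\partial\HH$, so neither $\overline{\HH}$ nor $\partial\HH$ is locally connected at $g$.
\end{proof}

Near $f_\omega$ only one cycle of period $p$ has multiplier close to $\omega$, so $\tau$ is a conjugacy invariant there. The projection of $\Rat$ to the moduli space is open. Hence the images of the sets $Y_k$ give the same conclusion in the moduli space.

\begin{proof}[Proof of Theorem \ref{periodic}]
If $\HH$ is not of disjoint type, some cycle attracts two critical points. By assumption they lie in its immediate basin, and Theorem \ref{main} applies.

For the converse we recall Milnor's argument \cite{Mi3}. Let $\HH$ be of disjoint type, with attracting cycles of periods $p_1,\dots,p_{2d-2}$. The maps having $2d-2$ distinct attracting cycles of these periods form a semi-algebraic set, by the Tarski--Seidenberg theorem. This set is a union of hyperbolic components, so $\HH$ is one of its connected components. Therefore $\HH$, $\overline{\HH}$ and $\partial\HH$ are semi-algebraic, and semi-algebraic sets are locally connected.
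\end{proof}

\end{document}
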